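\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title[Stable conical singularities]{Stable conical singularities of mean curvature flow with contact angle conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study mean curvature flow of hypersurfaces meeting a wall at a prescribed angle. In every dimension $n\geq2$ and for every obtuse angle, we find an open set of strictly convex drops that leave the wall before they vanish. The singularity is modelled on a mean convex, non-convex, asymptotically conical self-shrinker, and it persists under all small perturbations of the initial drop. Thus Huisken's theorem, the convexity estimates and the cylindrical classification of stable singularities all fail for this flow. The same stable singularity occurs in every Riemannian container whose prescribed angle is not identically a right angle.
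\end{abstract}
\maketitle

\section{Introduction}
This paper is about the singularities that a contact angle condition creates in mean curvature flow.

Let $n\geq2$. We write points of the half-space $\R^{n+1}_+$ as $X=(x,z)$ with $x\in\R^n$ and $z\geq0$, and set $\rho=|x|$ and $\omega=x/\rho$. The \emph{wall} is $\{z=0\}$. A \emph{drop} of angle $\theta$ is a compact region $K$ bounded by an embedded hypersurface $M$ and a part of the wall, called the \emph{wetted set}, such that $M$ meets the wall only along $\partial M$ and the interior angle there is $\theta$. If $\nu$ is the outward normal and $H$ the mean curvature, the flow is
\begin{equation}\label{eq:flow}
\langle\partial_tX,\nu\rangle=-H\quad\text{on }M_t,\qquad
\langle\nu,\partial_z\rangle=\cos\theta\quad\text{on }\partial M_t\subset\{z=0\}.
\end{equation}
Its maximal time of existence is denoted by $T$.

The same boundary condition has been studied in detail for graphs over a fixed domain $\Omega$, where the wall is $\partial\Omega\times\R$. Such graphs never become singular. This was shown by Huisken \cite{Hui89}, Altschuler and Wu \cite{AW} and Guan \cite{Guan} in Euclidean space, and by Zhou \cite{Zhou} in Riemannian products. Further convergence results are in \cite{GMWW,CHHL}. An example in \cite[Appendix A]{Zhou} shows that singularities appear once the product structure is given up. The next question is what the singularities at the wall look like.

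For $\theta=\pi/2$ the answer follows the theory of closed hypersurfaces. Convex drops shrink to round half-points \cite{Hui84,Stahl}. Singularity models of mean convex flows are convex \cite{HS,White,Edelen}. The only self-shrinkers that are mean convex, or stable modulo translations and dilations, are planes, spheres and cylinders \cite{Hui90,CM}. Conical singularities do occur for closed hypersurfaces \cite{CLSZ}, but in $\R^3$ a generic perturbation removes them \cite{CCMS}. For acute angles, Freire \cite{Freire} proved that concave graphs over the wall stay concave and exist only for a finite time.

Our goal is to show that the theory at the right angle does not carry over. From now on
$$\theta\in(\pi/2,\pi),\qquad p=-\cot\theta>0,\qquad k=n-1 .$$
A hypersurface of revolution $N=\{\rho=h(z)\}$ gives a solution $\sqrt{-2t}\,N$ of \eqref{eq:flow} exactly when
\begin{equation}\label{eq:ode}
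\frac{h''}{1+h'^2}-\frac kh+h-zh'=0,\qquad h'(0)=p .
\end{equation}

\begin{theorem}\label{thm:neck}
Problem \eqref{eq:ode} has exactly one positive nondecreasing solution $h$ on $[0,\infty)$ with at most linear growth. The \emph{neck} $N=N_\theta=\{\rho=h(z)\}$ has $H>0$, has a negative principal curvature at every point, and is asymptotic to a cone $\{\rho=\sigma z\}$ with $\sigma>p$. The linearization of the rescaled flow at $N$ has discrete spectrum. Its only nonnegative eigenvalues are the $n+1$ that come from translations in time and along the wall.
\end{theorem}

We write $\rho_0=h(0)$. Regular points are defined in Appendix \ref{app}.

\begin{Def}\label{def:detach}
A flow \emph{detaches conically} at a point $x_*$ of the wall if $T<\infty$ and the following hold, with $\lambda(t)=\sqrt{2(T-t)}$.
\begin{itemize}
\item[(i)] For every $Z>0$ and $t$ close to $T$, the part of $(K_t-x_*)/\lambda(t)$ in the slab $\{z\leq Z\}$ has the form $\{\rho\leq r(\omega,z,t)\}$, and $r\to h$ smoothly as $t\to T$.
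\item[(ii)] Every point with $z>0$ is regular at time $T$.
\end{itemize}
\end{Def}

In this case the limit $K_T$ has positive volume, touches the wall only at $x_*$, and has the tangent cone $\{\rho\leq\sigma z\}$ there (Lemma \ref{lem:band}). Let $\cU_\theta$ be the set of drops whose flow detaches conically. Our main result assumes no symmetry.

\begin{theorem}\label{thm:main}
For every $n\geq2$ and every $\theta\in(\pi/2,\pi)$, the set $\cU_\theta$ is open in the $C^{2,\alpha}$ topology on drops of angle $\theta$, and it contains strictly convex drops.
\end{theorem}

Here strictly convex means that the second fundamental form is positive definite. So an open set of convex drops does not shrink to a point. These flows have $H>0$, but along the contact line $H\to\infty$ and
$$\frac{\kappa_{\min}}{H}\longrightarrow-\frac{k-\rho_0^2}{\rho_0^2}<0 .$$
Hence no convexity estimate holds, and the conical singularity cannot be perturbed away.

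In the rotationally symmetric convex class, detachment along $N$ is the only alternative to extinction.

\begin{theorem}\label{thm:convex}
Let $K_0$ be a strictly convex drop of angle $\theta$.
\begin{itemize}
\item[(i)] If $K_0$ is rotationally symmetric about the $z$-axis, then either the volume of $K_t$ tends to zero or $K_0\in\cU_\theta$.
\item[(ii)] Suppose that the wetted set lies in a disc of radius $a$, and that $K_0\supset B\cap\R^{n+1}_+$ for a ball $B$ of radius $R$ with centre at height at least $R|\cos\theta|$. If $\sqrt n\,a<\rho_0R$, then the volume of $K_t$ stays bounded away from zero on $[0,T)$.
\item[(iii)] The round spherical cap belongs to $\cU_\theta$ whenever
$$\sqrt n\,\sin\theta\leq\sqrt{n-1+\pi/8}-\sqrt{\pi/8}.$$
\end{itemize}
\end{theorem}

The condition in (iii) holds for $n=2$ and $\theta\geq157^\circ$, and for each obtuse angle in all large dimensions.

The phenomenon is not tied to a flat wall or a constant angle. In a Riemannian manifold with boundary we read Definition \ref{def:detach} in Fermi coordinates at $x_*$, with $z$ the distance to the boundary.

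\begin{theorem}\label{thm:riem}
Let $\cN$ be a Riemannian manifold with boundary, of dimension $n+1\geq3$, and let $\vartheta:\partial\cN\to(0,\pi)$ be a smooth prescribed angle. If $\vartheta(x_0)>\pi/2$, then every neighbourhood of $x_0$ contains a nonempty open set of mean convex drops whose flows detach conically at some point $x_*$, with model $N_{\vartheta(x_*)}$.
\end{theorem}

Exchanging the two sides of $M$ replaces $\vartheta$ by $\pi-\vartheta$, so the theorem also applies where the angle is acute. There it describes the closing of a dry spot in a film that is a graph over the wall. In particular, stable conical singularities occur in the cylinders $\Omega\times\R$ of \cite{Zhou} for every prescribed angle that is not identically $\pi/2$.

We now explain the proof. In the closed case one controls stable shrinkers with Simons' identity, which here acquires a boundary term of the wrong sign. We use instead the speed $V=h-zh'$ of the profile and show that $w=hV$ is increasing. This one inequality gives the uniqueness of $N$. It makes $1/V$ a strict supersolution for all spherical harmonics of degree at least two, and it makes $(h/V)'$ a strict supersolution for the differentiated radial problem. Nonlinear stability then follows by iteration: if the flow is $\e$-close to $N$ at one scale, it is $\e/2$-close at a smaller scale after a change of centre. Barriers of quadratic growth control the conical end.

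The profile $h$ is one of the self-shrinking ends constructed by Kleene and M{\o}ller \cite{KM}; we derive the properties we need directly. Radial closing of holes was analysed by Galaktionov, Hulshof and V\'azquez \cite{GHV} for the flame propagation problem, which is the formal small slope limit of \eqref{eq:flow}. For the porous medium equation radial hole closing is unstable under non-radial perturbations \cite{AABL}, in contrast with Theorem \ref{thm:main}. Our iteration follows the pattern of improvement of flatness \cite{Savin}, and the intersection counting in Section 5 follows Altschuler, Angenent and Giga \cite{AAG}. We do not classify all singularities of \eqref{eq:flow}. In particular, we do not decide whether Theorem \ref{thm:convex}(i) holds without symmetry.

Section 2 proves Theorem \ref{thm:neck}. Section 3 contains the barriers and the linearization of the flow. Openness of $\cU_\theta$ is proved in Section 4, convex drops are treated in Section 5, and Theorem \ref{thm:riem} is proved in Section 6. Appendix \ref{app} states the standard facts (A1)--(A5) used throughout.

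\section{The geometry of the neck}
Here we construct $N$ and locate the spectrum of its linearization. For a positive solution of \eqref{eq:ode} put
$$q=h',\qquad V=h-zq,\qquad w=hV,\qquad\eta=h/V .$$
The equation gives
\begin{equation}\label{eq:sys}
q'=\frac{(1+q^2)(k-w)}h,\qquad V'=-zq',\qquad w'=qV-z(1+q^2)(k-w).
\end{equation}
At a point $z>0$ with $w'=0$ we have $q'=q/z-q^2/h$. Differentiating the last equation and inserting this relation, we find
\begin{equation}\label{eq:crit}
w''=-\frac{2wq^2}{h^2}\,(1+k-w)\qquad\text{wherever }w'=0,\ z>0 .
\end{equation}

\begin{lem}\label{lem:exist}
Problem \eqref{eq:ode} has a solution on $[0,\infty)$ with
\begin{equation}\label{eq:good}
0<w<k,\qquad w'>0 .
\end{equation}
For any such solution, $q$ increases to a finite limit $\sigma$, $w\to k$, and $\eta$ increases from $1$ to $\infty$. Moreover
\begin{equation}\label{eq:bounds}
0<h-\sigma z\leq V\leq\min\{\rho_0,k/h\},\qquad 0\leq zq'=-V'<\frac{qV}h<\sigma .
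\end{equation}
\end{lem}

\begin{proof}
Take $h(0)=s\in(0,\sqrt k)$, so that $w(0)=s^2$ and $w'(0)=ps>0$. Let $[0,z_s)$ be the largest interval on which \eqref{eq:good} holds. On it $q'>0$ and $V>0$. Hence $h/z$ decreases and $q<h/z$, so the solution cannot blow up at $z_s$. If $z_s<\infty$, there are two cases:
\begin{itemize}
\item[(A)] $w(z_s)=k$, and then $w'(z_s)=qV>0$;
\item[(B)] $w(z_s)<k$ and $w'(z_s)=0$, and then $w''(z_s)<0$ by \eqref{eq:crit}.
\end{itemize}
Both crossings are transversal, so the two cases define disjoint open sets of parameters. Case (A) holds for $s$ near $\sqrt k$.

As $s\to0$, the functions $h(sy)/s$ converge to the solution of $\hat h''=k(1+\hat h'^2)/\hat h$ with $\hat h(0)=1$ and $\hat h'(0)=p$. Its derivative is unbounded, since otherwise it would be global with $\hat h''\geq c/(1+y)$. Thus $\hat h-y\hat h'=1-\int_0^yu\,\hat h''(u)\,du$ becomes negative at some $y_1$. For small $s$ we therefore have $w=O(s^2)$ on $[0,sy_1]$ and $w(sy_1)<0$, which forces (B). By connectedness, $z_s=\infty$ for some $s$.

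For such a solution $q$ increases and $h/z$ decreases to the same finite limit $\sigma$. If $\lim w<k$, then $q'\geq c/(1+z)$, which is impossible. The function $V$ is positive and decreasing, and $w'>0$ means $-V'<qV/h$. The remaining claims follow.
\end{proof}

\begin{lem}\label{lem:unique}
Every positive nondecreasing solution of \eqref{eq:ode} on $[0,\infty)$ with at most linear growth satisfies \eqref{eq:good}, and only one solution satisfies \eqref{eq:good}.
\end{lem}

\begin{proof}
Suppose that $h(0)\geq\sqrt k$ or that (A) holds. By \eqref{eq:sys} and $q\geq0$, eventually $w\geq k+c$ with $c>0$. Then $q'\leq-c'/(1+z)$, contradicting $q\geq0$.

Suppose that (B) holds. By \eqref{eq:crit}, $w$ has no further critical point while it is positive, and by \eqref{eq:sys} we have $w'<0$ wherever $w\leq0$. So $w\leq w(z_s)<k$ from then on. This gives $q'\geq c/(1+z)$, contradicting linear growth. Hence \eqref{eq:good} holds.

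For uniqueness we use $\log\eta\in[0,\infty)$ as independent variable and denote its derivative by a dot. Put
$$P=(1+q^{-2})(k-w)>0,\qquad D=1+(\eta-1)P .$$
By \eqref{eq:sys}, the $z$-derivatives of $\log\eta$, $\log q$ and $\log w$ are $qD/h$, $qP/h$ and $q(2-D)/h$. Thus $D<2$, and
\begin{gather*}
\frac{\dot q}q=\frac PD,\qquad \frac{\dot w}w=\frac2D-1,\\
\dot P=-\frac1D\Big[\big(k(1+q^{-2})-P\big)(2-D)+\frac{2P^2}{1+q^2}\Big].
\end{gather*}
For fixed $\eta$, the quotient $P/D$ is strictly increasing in $P$. For fixed $\eta$ and $P$, the expression for $\dot P$ is strictly increasing in $q$.

Let two solutions satisfy \eqref{eq:good} with $h_1(0)<h_2(0)$. At $\eta=1$ we have $q_1=q_2$ and $P_1>P_2$. As long as $P_1>P_2$, the ratio $q_1/q_2$ increases. At a first point with $P_1=P_2$ we would then have $\dot P_1>\dot P_2$, which is impossible. So $P_1>P_2$ and $D_1\geq D_2$ throughout, and $w_1/w_2$ is nonincreasing. But this ratio starts below $1$ and tends to $k/k=1$.
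\end{proof}

From now on $h$ is this solution. Its profile curvature is $-q'(1+q^2)^{-3/2}<0$, and $H=V(1+q^2)^{-1/2}>0$. The ratio of the two is $-(k-w)/w$.

\begin{lem}\label{lem:radius}
We have $\sqrt{k+\pi/8}-\sqrt{\pi/8}<\rho_0<\sqrt k$.
\end{lem}

\begin{proof}
The upper bound is $w(0)<k$. Let $I(z)=\int_0^zy(1+q^2)\,dy$. By \eqref{eq:sys}, $\big((k-w)e^{-I}\big)'=-qVe^{-I}$. Convexity gives $zq\geq h-\rho_0$, hence $I\geq(h-\rho_0)^2/2$. Therefore
$$k-\rho_0^2=\int_0^\infty qVe^{-I}dz<\rho_0\int_0^\infty e^{-(h-\rho_0)^2/2}q\,dz=\rho_0\sqrt{\pi/2}.\qedhere$$
\end{proof}

Given a flow, its \emph{rescaled flow} about the origin and time $0$ is $e^\tau K_t$, where $t=-e^{-2\tau}/2$. For a hypersurface of revolution $\rho=r(z,\tau)$ it reads
$$r_\tau=\cQ[r]:=\frac{r_{zz}}{1+r_z^2}-\frac kr+r-zr_z .$$
For a general \emph{radial graph} $\rho=r(\omega,z,\tau)$, one adds $r^{-2}\Delta_\omega r$ and terms that are at least quadratic in the $\omega$-derivatives of $r$ and $r_z$. The boundary condition is $r_z=p\,(1+r^{-2}|\nabla_\omega r|^2)^{1/2}$. The linearization at $h$ is therefore
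\begin{equation}\label{eq:lin}
v_\tau=\cJ v:=\cJ_0v+h^{-2}\Delta_\omega v,\qquad v_z=0\ \text{ at }z=0,
\end{equation}
where
$$\cJ_0v=Ev_{zz}-Bv_z+\Big(1+\frac k{h^2}\Big)v,\qquad E=\frac1{1+q^2},\qquad B=z+2E^2qq' .$$
The weight $m=\sqrt E\,h^ke^{-(h^2+z^2)/2}$ satisfies $(Em)'=-Bm$. So $\cJ$ is self-adjoint on $L^2(m\,dz\,d\omega)$ with the Neumann condition.

\begin{lem}\label{lem:spec}
The operator $\cJ$ has discrete spectrum, and $\cJ V=2V$ and $\cJ\omega_i=\omega_i$ for $1\leq i\leq n$. On the orthogonal complement of these functions, $\cJ\leq-\delta$ for some $\delta\in(0,1/2]$.
\end{lem}

\begin{proof}
Since $B\geq z$, an integration by parts gives
$$\int z^2v^2m\leq2\int v^2m+4\int Ev_z^2m .$$
The potential is bounded, so the form domain embeds compactly in $L^2$ and the spectrum is discrete. It remains to identify the nonnegative eigenvalues. Equation \eqref{eq:ode} and its derivative give
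\begin{equation}\label{eq:JV}
\cJ_0V=2V,\qquad \cJ_0h=2V+\frac{2E(k-w)}h,
\end{equation}
and $V'(0)=0$. We decompose into spherical harmonics in $\omega$.

\emph{Degree at least two.} On these harmonics $\Delta_\omega\leq-2n$. From \eqref{eq:JV} and \eqref{eq:bounds},
$$\Big(\cJ_0-\frac{2n}{h^2}\Big)\frac1V=\frac2V\Big(E\,\frac{V'^2}{V^2}-\frac1{h^2}\Big)\leq-\frac{2E}{h^2}\cdot\frac1V .$$
The function $1/V$ is positive and satisfies the Neumann condition. Hence $-\langle\cJ v,v\rangle\geq\int2Eh^{-2}v^2m>0$ for every nonzero $v$ in this sector.

\emph{Degree zero.} Write $v=Vg$ and $\mu=mV^2$. Then
$$\mathcal Ag:=V^{-1}(\cJ_0-2)(Vg)=\mu^{-1}(\mu Eg')' .$$
We must show that every nonzero Neumann eigenvalue $\ell$ of $-\mathcal A$ exceeds $2$. By \eqref{eq:JV},
$$\mathcal A\eta+2\eta=\psi:=2+2E\,\frac{k-w}w .$$
Here $\psi'<0$, because $q$ and $w$ increase. The function $U_0=\mu E\eta'$ is positive on $[0,\infty)$ and satisfies
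$$\Big(\frac{U_0'}\mu\Big)'=-(2+\chi)\frac{U_0}{\mu E},\qquad\chi=-\frac{\psi'}{\eta'}>0 .$$
Multiplying by $U^2/U_0$ and integrating by parts, we obtain
\begin{equation}\label{eq:hardy}
\int\frac{U'^2}\mu\geq\int(2+\chi)\frac{U^2}{\mu E}
\end{equation}
for compactly supported $U$ with $U(0)=0$. By approximation and Fatou's lemma, \eqref{eq:hardy} holds for $U=\int_0^zg\mu$ whenever $g\in L^2(\mu)$ has mean zero. If $g$ is an eigenfunction with eigenvalue $\ell>0$, then $U=-\mu Eg'/\ell$, and \eqref{eq:hardy} gives
$$\int g^2\mu>\frac2{\ell^2}\int\mu Eg'^2=\frac2\ell\int g^2\mu .$$
So $\ell>2$, and the second eigenvalue of $\cJ_0$ is negative.

\emph{Degree one.} The operator is $\cJ_0-k/h^2$. The constant function is a positive eigenfunction with eigenvalue $1$. By the min-max principle, the second eigenvalue is at most that of $\cJ_0$.
\end{proof}

Lemmas \ref{lem:exist}, \ref{lem:unique} and \ref{lem:spec} prove Theorem \ref{thm:neck}.

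\section{Estimates along the flows}
We now show that a flow which starts close to $N$ follows the linear equation \eqref{eq:lin}. Unless stated otherwise, constants depend only on $n$ and $\theta$. Put
$$\Phi(z)=2-z+z^2\geq1 .$$

\begin{lem}\label{lem:barrier}
There are constants $\Lambda$ and $Z_0$ with the following property. Let $\beta=\beta_0e^{\gamma\tau}$ with $\beta_0>0$, and let $r^\pm=h\pm\beta\Phi$. At points where $r^\pm\geq h/2$,
$$\pm\big(r^\pm_\tau-\cQ[r^\pm]\big)\geq\beta$$
provided that $\gamma=\Lambda$, or that $-1/2\leq\gamma\leq0$ and $z\geq Z_0$. Also $r^\pm_z=p\mp\beta$ at $z=0$.
\end{lem}

\begin{proof}
For $v=\pm\beta\Phi\geq-h/2$ we have
$$\big|\cQ[h+v]-(v-zv_z)\big|\leq|v_{zz}|+h''|v_z|+\frac{2k|v|}{h^2}\leq C_1\beta$$
by \eqref{eq:bounds}. Since $\Phi-z\Phi'=2-z^2$, the quantity in the statement is at least $\beta(\gamma\Phi+z^2-2-C_1)$. Take $\Lambda=C_1+3$ and $Z_0=\sqrt{2C_1+8}$.
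\end{proof}

We use the notion of $R$-regularity and the constant $\Gamma=\Gamma(n)$ from (A3). By \eqref{eq:bounds} the curvature of $N$ is $O(1/z)$. So we can fix $Z_1$ such that $N$ is $4\Gamma$-regular at every point of the half-space with $z\geq Z_1$.

\begin{Def}\label{def:close}
A drop $K$ is \emph{$\e$-close} if:
\begin{itemize}
\item[(a)] in the slab $\{z\leq\e^{-2/3}\}$, we have $\{\rho\leq h-\e\Phi\}\subset K\subset\{\rho\leq h+\e\Phi\}$;
\item[(b)] in the slab $\{z\leq2Z_1\}$, we have $K=\{\rho\leq h+v\}$ with $\|v\|_{C^3}\leq1$;
\item[(c)] $M$ is $\Gamma$-regular at every point with $z\geq Z_1$.
\end{itemize}
A flow is $\e$-close at $(x,t,\lambda)$, where $x$ is a point of the wall, if $(K_t-x)/\lambda$ is $\e$-close.
\end{Def}

\begin{lem}\label{lem:linear}
Let $K^i_t$ be flows that are $\e_i$-close at $(0,-1/2,1)$, with $\e_i\to0$, and fix $L>0$. For large $i$ the rescaled flows exist for $0\leq\tau\leq L$, and the following hold.
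\begin{itemize}
\item[(i)] In the slab $\{z\leq e^\tau\e_i^{-2/3}/2\}$, the rescaled drop lies between the two regions $\{\rho\leq h\pm2\e_ie^{\Lambda\tau}\Phi\}$.
\item[(ii)] In each fixed slab the rescaled hypersurfaces are radial graphs $\rho=h+v_i$. A subsequence of $v_i/\e_i$ converges, smoothly on compact subsets of $\{z\geq0,\ 0<\tau\leq L\}$, to a solution $v$ of \eqref{eq:lin} with $|v|\leq2e^{\Lambda\tau}\Phi$.
\end{itemize}
\end{lem}

\begin{proof}
We first argue on the part of the time interval on which the flow exists. Let $\zeta_i=\e_i^{-2/3}/2$, so that $\e_i\zeta_i\to0$ and $\e_i\zeta_i^2\to\infty$. By (a), a point of height $\zeta_i$ with $|\rho-\sigma\zeta_i|\geq\frac32\e_i\zeta_i^2$ has distance from $M^i_{-1/2}$ tending to infinity. Comparison with shrinking balls gives, for large $i$ and $t\leq0$,
\begin{equation}\label{eq:top}
\{\rho\leq\sigma\zeta_i-\tfrac32\e_i\zeta_i^2\}\subset K^i_t\subset\{\rho\leq\sigma\zeta_i+\tfrac32\e_i\zeta_i^2\}\qquad\text{on }\{z=\zeta_i\}.
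\end{equation}
Take the barriers of Lemma \ref{lem:barrier} with $\beta=2\e_ie^{\Lambda\tau}$. They satisfy $\beta\Phi\leq h/2$ in the slab of (i). In unrescaled variables, their radii at height $\zeta_i$ differ from $\sigma\zeta_i$ by at least $(2-o(1))\e_i\zeta_i^2$. By \eqref{eq:top} there is no contact at that height, and (A2) gives (i).

Next we work in unrescaled variables, with $-1/2\leq t\leq-e^{-2L}/2$. By (c) and (A3), $M^i_t$ is $1$-regular at all points with $z\geq Z_1$, and none of these points becomes singular. By (i), $K^i_t$ is squeezed onto the model region in each fixed slab. Thus in each slab $\{Z_1\leq z\leq Z\}$ the hypersurface is a single sheet of bounded curvature that converges uniformly to $\sqrt{-2t}\,N$. By interpolation it is a radial graph that converges in $C^1$.

Consider the largest time interval on which $M^i_t\cap\{z\leq2Z_1\}$ is a radial graph whose gradient differs from that of the model by at most $1$. It is nontrivial by (a), (b) and interpolation. On this interval (b) and (A4) give uniform $C^{2,\alpha}$ bounds in $\{z\leq3Z_1/2\}$. Interpolating with (i), the difference of the gradients tends to zero there, and we have just seen the same for $Z_1\leq z\leq2Z_1$. So the interval is the whole time interval, and no point with $z\leq Z_1$ becomes singular either. By (A1) the flow exists up to $\tau=L$.

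By (A4) and interpolation, $v_i\to0$ smoothly on compact sets with $\tau>0$. Subtracting the equation for $h$ from that for $h+v_i$, we see that $v_i$ solves a homogeneous linear oblique derivative problem whose coefficients converge smoothly to those of \eqref{eq:lin}. Now (ii) follows from (i) and the Schauder estimates.
\end{proof}

\section{Convergence of the flows}
The spectral gap turns the previous lemma into a contraction from one scale to the next.

\begin{pro}\label{pro:improve}
There are constants $L$, $C$ and $\e_0>0$ with the following property. If a flow is $\e$-close at $(x,t,\lambda)$ with $\e\leq\e_0$, then it is $\e/2$-close at some $(x',t',\lambda')$ with $t<t'<T$ and
$$\lambda'=e^{-L}\lambda,\qquad|x'-x|\leq C\e\lambda,\qquad\big|(t'+\tfrac12\lambda'^2)-(t+\tfrac12\lambda^2)\big|\leq C\e\lambda^2 .$$
\end{pro}

\begin{proof}
Normalize so that $(x,t,\lambda)=(0,-1/2,1)$. The constants $C$, $C_2$ and $C_3$ below do not depend on $L$. We fix $L$ so that
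\begin{equation}\label{eq:L}
C_3e^{-\delta L}\leq\tfrac12,\qquad e^L\geq\max\{16,\Gamma\}.
\end{equation}
It suffices to show that in any sequence of $\e_i$-close flows with $\e_i\to0$, some member satisfies the conclusion. Apply Lemma \ref{lem:linear} on $[0,L+1]$ and pass to the subsequence given there.

\emph{Step 1: the linear limit.} The limit $v$ has polynomial growth. An energy estimate with cutoff functions therefore shows that $v(\tau)=e^{(\tau-1)\cJ}v(1)$ for $\tau\geq1$. The norm of $v(1)$ in $L^2(m)$ is bounded independently of $L$. By Lemma \ref{lem:spec}, there are $s\in\R$ and $y\in\R^n$ with $|s|+|y|\leq C$ such that
$$\hat v=v-se^{2\tau}V-e^\tau\langle y,\omega\rangle$$
has $L^2(m)$ norm at most a constant times $e^{-\delta\tau}$ for $\tau\geq1$. Local parabolic estimates for $\tau\geq2$, and the pointwise bound on $v$ for $\tau\leq2$, give
\begin{equation}\label{eq:near}
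|\hat v|\leq C_2e^{-\delta\tau}\qquad\text{for }z\leq Z_0,\ 1\leq\tau\leq L .
\end{equation}

\emph{Step 2: the new centre.} Rescale about the point $\e_iy$ and the time $\e_is$:
$$\hat K^i_\tau=e^\tau(K^i_t-\e_iy),\qquad t=\e_is-\tfrac12e^{-2\tau},\qquad1\leq\tau\leq L .$$
In each fixed slab this is a radial graph $\rho=h+\hat v_i$. Since $\partial_\lambda\big(\lambda h(z/\lambda)\big)=V(z/\lambda)$, Taylor expansion gives $\hat v_i/\e_i\to\hat v$ locally uniformly. By \eqref{eq:near}, for large $i$,
\begin{equation}\label{eq:near2}
|\hat v_i|\leq2C_2\e_ie^{-\delta\tau}\qquad\text{for }z\leq Z_0 .
\end{equation}

\emph{Step 3: the conical end.} At $\tau=1$ the change of centre and scale has size $O(\e_i)$, and $V$ is bounded. By Lemma \ref{lem:linear}(i) there is therefore $C_3>\max\{2,2C_2\}$ such that, in the slab $\{z\leq e\zeta_i\}$, the drop $\hat K^i_1$ lies strictly between the regions $\{\rho\leq h\pm C_3\e_ie^{-\delta}\Phi\}$.

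Use Lemma \ref{lem:barrier} with $\beta=C_3\e_ie^{-\delta\tau}$ on $Z_0\leq z\leq e^\tau\zeta_i$. There is no contact at $z=Z_0$ by \eqref{eq:near2}. There is none at $z=e^\tau\zeta_i$ by \eqref{eq:top}, because in unrescaled variables the barriers there differ from the cone by at least $(C_3-o(1))\e_i\zeta_i^2$. By (A2) and \eqref{eq:near2}, the drop $\hat K^i_L$ lies between $\{\rho\leq h\pm C_3\e_ie^{-\delta L}\Phi\}$ for $z\leq e^L\zeta_i$. In view of \eqref{eq:L}, this is condition (a) for $\e_i/2$.

\emph{Step 4: the other conditions.} Condition (b) holds for large $i$, since $\hat v_i\to0$ smoothly. For the same reason, and by the choice of $Z_1$, condition (c) holds at heights between $Z_1$ and $e^LZ_1$. At greater heights the unrescaled hypersurface is $1$-regular by (A3). Hence the rescaled one is $e^L$-regular there, and $e^L\geq\Gamma$.
\end{proof}

\begin{pro}\label{pro:converge}
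If $\e_0$ is small enough, then a flow that is $\e_0$-close at some $(x_0,t_0,\lambda_0)$ detaches conically.
\end{pro}

\begin{proof}
Iterate Proposition \ref{pro:improve}. The flow is $\e_j$-close at $(x_j,t_j,\lambda_j)$, with $\e_j=2^{-j}\e_0$ and $\lambda_j=e^{-jL}\lambda_0$. The points $x_j$ and the times $t_j+\lambda_j^2/2$ converge to limits $x_*$ and $t_*$, and
\begin{equation}\label{eq:centres}
|x_*-x_j|\leq2C\e_j\lambda_j,\qquad|t_*-t_j-\tfrac12\lambda_j^2|\leq2C\e_j\lambda_j^2 .
\end{equation}
We have $t_j<T$ for all $j$, and by (a) the wetted set of $K_{t_j}$ shrinks to $x_*$. So $T=t_*$.

Apply Lemma \ref{lem:linear}, on the interval $[0,2L+1]$, to the sequence of flows normalized at $(x_j,t_j,\lambda_j)$. It shows that they converge smoothly to the model at the times $t\in[t_{j+1},t_{j+2}]$. Together with \eqref{eq:centres}, this is Definition \ref{def:detach}(i).

If $4C\e_0\leq1$, then $T\leq t_j+\lambda_j^2$. By (c) and (A3), every point with $z\geq Z_1\lambda_j$ is regular at time $T$. Letting $j\to\infty$ gives (ii).
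\end{proof}

The next lemma provides the converse.

\begin{lem}\label{lem:band}
Suppose a flow satisfies Definition \ref{def:detach}(i). Then all points of sufficiently small positive height are regular at time $T$, and the slice of $K_T$ at height $z$ lies between two discs centred above $x_*$ with radii $(\sigma\pm o(1))z$ as $z\to0$.

If (ii) also holds, then for $t$ close to $T$ the hypersurface $M_t$ is $2\Gamma\lambda(t)$-regular at every point with $z\geq Z_1\lambda(t)$.
\end{lem}

\begin{proof}
Let $Y$ be a point of small height $z$, and choose $t'$ with $\lambda(t')=z/Z_1$. By (i), $M_{t'}$ is $2\Gamma\lambda(t')$-regular at $Y$. By (A3), $Y$ is regular at time $T$, and $M_t$ is $(2z/Z_1)$-regular at $Y$ for all $t\in[t',T)$.

Now fix a large $R$ and take $\lambda(t')=z/R$ instead. By (i), \eqref{eq:bounds} and comparison with shrinking balls, the slice of $K_T$ at small height $z$ lies between discs of radii $\sigma z\pm C\lambda(t')$, with $C$ independent of $R$. Letting $R\to\infty$ proves the second claim.

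For the last claim fix a small height $z_*$. The range $Z_1\lambda(t)\leq z\leq\Gamma Z_1\lambda(t)$ is covered by (i). The range $\Gamma Z_1\lambda(t)\leq z\leq z_*$ is covered by the first paragraph. For $z\geq z_*$, condition (ii) and compactness give a radius of regularity that is independent of $t$.
\end{proof}

\begin{proof}[Proof that $\cU_\theta$ is open]
Let $K_0\in\cU_\theta$. By Definition \ref{def:detach} and Lemma \ref{lem:band}, for $t$ close to $T$ the drop $(K_t-x_*)/\lambda(t)$ is $\e_0$-close with room to spare. Namely, (a) holds with $\e_0\Phi/2$ in place of $\e_0\Phi$, (b) holds with the bound $1/2$, and (c) holds with $2\Gamma$. Fix such a $t$. By (A1), the flow of every drop sufficiently near $K_0$ is $\e_0$-close at $(x_*,t,\lambda(t))$. Proposition \ref{pro:converge} shows that it detaches conically.
\end{proof}

\section{Convex drops}
In this section we prove Theorem \ref{thm:convex} and finish the proof of Theorem \ref{thm:main}. We compare with the necks that pinch at time $s$,
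$$h^s(z,t)=\lambda h(z/\lambda),\qquad\lambda=\sqrt{2(s-t)} .$$
Since $V>0$, for fixed $t$ these graphs foliate the region $\{\rho>\sigma z\}$.

\begin{proof}[Proof of Theorem \ref{thm:convex}(ii)]
Centre the disc at the origin. The tangent planes along the contact line show that $K_0\subset\{\rho\leq a+pz\}$. Since $h\geq\rho_0+pz$, the drop lies inside the neck $h^s$ with $s=a^2/(2\rho_0^2)$. By (A2) it stays inside, so $T\leq s$.

The ball concentric with $B$ of radius $\sqrt{R^2-2nt}$ meets the wall, if at all, at an angle at least $\theta$. By (A2) its part in the half-space stays in $K_t$. The hypothesis says that $s<R^2/(2n)$, so this ball has a definite size up to time $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}(i)]
The time $T$ is finite by the first part of the previous proof.

\emph{Step 1: the shape of the profile.} The functions $H$ and $\langle\nu,\partial_{x_1}\rangle$ are normal velocities of families of solutions. Hence they solve the linearization of \eqref{eq:flow}, a linear parabolic equation with a Robin condition. By the maximum principle $H>0$ on $M_t$, and $\langle\nu,\partial_{x_1}\rangle>0$ on $M_t\cap\{x_1>0\}$. So $K_t$ decreases, and $M_t$ is a graph $\rho=r(z,t)$ that closes up on the axis.

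The slope $u=r_z$ satisfies
\begin{equation}\label{eq:slope}
u_t=\Big(\frac{u_z}{1+u^2}\Big)_z+\frac k{r^2}\,u .
\end{equation}
It equals $p$ at $z=0$, is negative near the top, and initially changes sign once. By (A5) it has exactly one zero at all times. Let $a(t)=r(0,t)$ and $b(t)=\max r(\cdot,t)$. Both decrease. Then $M_t$ consists of an upper graph $z=f(\rho,t)$ over $\{\rho<b(t)\}$, a lower graph $z=g(\rho,t)$ over $\{a(t)\leq\rho<b(t)\}$, and the sphere where they meet.

If $b(T)=0$, the volume tends to zero. Assume from now on that $b(T)>0$.

\emph{Step 2: regularity away from the axis.} By (A4), $f$ is smooth on $\{\rho<b(T)\}$ up to time $T$. By the strong maximum principle, $f_\rho<0$ for $0<\rho<b(T)$ up to time $T$. Let $z_2=f(b(T)/2,T)>0$. For $t$ near $T$, both $1/r$ and $u$ are bounded at $z=z_2$.

Suppose $a(T)>0$. Since $r$ has no interior minimum, it is bounded below on $[0,z_2]$. The maximum principle for \eqref{eq:slope} then bounds $u$ there. By (A4) every point is regular at time $T$, contradicting (A1). So $a(T)=0$.

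It follows in the same way that $g$ is smooth with $g_\rho>0$ on $\{0<\rho<b(T)\}$ up to time $T$. Put $z_1=g(b(T)/2,T)\in(0,z_2)$. The maximum principle for \eqref{eq:slope} on $[z_1,z_2]$ gives regularity in that range. Hence all singular points lie on the segment
\begin{equation}\label{eq:segment}
\{\rho=0,\ 0\leq z\leq g(0+,T)\}.
\end{equation}
Moreover $r$ is increasing on $[0,z_1]$ for $t$ near $T$.

\emph{Step 3: the size of the contact sphere.} Fix a rotationally symmetric drop $K'$ of angle $\theta$ inside $\{\rho<1,\ z<1\}$. For some $c>0$, its flow is smooth on $[0,c]$ and its wetted radius stays at least $c$. For $t$ near $T$ we have $a(t)K'\subset K_t$. Since $a(T)=0$, (A2) gives $T-t\geq c\,a(t)^2$.

For any $s>0$, the difference $r-h^s$ solves a linear parabolic equation with the Neumann condition at $z=0$, and it is negative near the top of the drop. At $t=0$ it is strictly decreasing, because $r$ is concave and $h^s$ is strictly convex with the same slope at $z=0$. By (A5) it changes sign at most once, and then from positive to negative. This has two consequences.

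First, if $r(0,t)\leq h^s(0,t)$, then $r(\cdot,t)\leq h^s(\cdot,t)$. Take $s=t+a(t)^2/(2\rho_0^2)$. By (A2) we get $T\leq s$. Together with the previous bound this yields
\begin{equation}\label{eq:typeI}
\rho_0\lambda(t)\leq a(t)\leq C\lambda(t),\qquad r(z,t)\leq C\lambda(t)+\sigma z .
\end{equation}

Second, a point of the profile with $r>\sigma z$ lies on some neck $h^s$, and there $r_z\leq h^s_z<\sigma$.

\emph{Step 4: the blow-up.} Let $\tilde r(z,\tau)$ be the profile rescaled about the origin and the time $T$. On any bounded interval and for large $\tau$, it is increasing and satisfies $\rho_0\leq\tilde r\leq C+\sigma z$. For $z<\rho_0/\sigma$, Step 3 gives $\tilde r_z<\sigma$. Away from the wall, apply the interior gradient estimate in (A4) to the bounded graph $x_1=(r^2-x_2^2-\dots-x_n^2)^{1/2}$ at scale $\lambda(t)$. This bounds $\tilde r_z$ on compact subsets of $(0,\infty)$. By (A4) all derivatives of $\tilde r$ are locally bounded, uniformly for large $\tau$.

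The rescaled flow has normal velocity $\langle X,\nu\rangle-H$. If $W_\tau$ is its wetted set, the first variation formula and the angle condition give the analogue of Huisken's monotonicity formula \cite{Hui90}:
$$\frac d{d\tau}\Big(\int_{M_\tau}e^{-|X|^2/2}-\cos\theta\int_{W_\tau}e^{-|X|^2/2}\Big)=-\int_{M_\tau}\big(H-\langle X,\nu\rangle\big)^2e^{-|X|^2/2}.$$
The quantity in parentheses is nonnegative. So every subsequential limit of $\tilde r(\cdot,\tau)$ as $\tau\to\infty$ solves \eqref{eq:ode}. Such a limit is positive, nondecreasing and of at most linear growth, hence equal to $h$ by Lemma \ref{lem:unique}. This is Definition \ref{def:detach}(i).

By Lemma \ref{lem:band}, the slices of $K_T$ at small positive heights have positive radius. So $g(0+,T)=0$, and \eqref{eq:segment} gives Definition \ref{def:detach}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}(iii)]
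The cap of radius $1$ has its centre at height $|\cos\theta|$ and has wetted radius $\sin\theta$. By Lemma \ref{lem:radius}, the hypothesis implies $\sqrt n\sin\theta<\rho_0$. Now apply (ii) and then (i).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
For $\ell>1$, let $K_0$ be the part in $\R^{n+1}_+$ of the spheroid
$$\rho^2+\frac{(z-d)^2}{\ell^2}\leq1,\qquad d=\frac{p\ell^2}{\sqrt{1+p^2\ell^2}} .$$
It is a strictly convex drop of angle $\theta$, with wetted radius $(1+p^2\ell^2)^{-1/2}$. For large $\ell$ it contains the unit ball centred at height $d>1$, and Theorem \ref{thm:convex}(ii) applies. By Theorem \ref{thm:convex}(i), $K_0\in\cU_\theta$.
\end{proof}

\section{Riemannian containers}
At small scales, a curved wall and a variable angle produce errors that are negligible in Sections 3 and 4. The one new point is that the model changes with the centre. We write $h_\theta$ for the profile of $N_\theta$ and set $\theta_0=\vartheta(x_0)$.

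\begin{lem}\label{lem:lip}
For $\theta$ near $\theta_0$, the profile $h_\theta$ depends continuously on $\theta$ in $C^\infty_{\rm loc}$, and the constants $\Lambda$, $Z_0$, $Z_1$ can be chosen uniformly. Moreover $|h_\theta-h_{\theta'}|\leq C|\theta-\theta'|\,\Phi$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:radius} and \eqref{eq:sys}, the slope $q$ is uniformly bounded on a fixed interval $[0,z']$. Beyond it, $q<h(z')/z'$. So $\sigma$ is uniformly bounded, and also $\sigma>p$. The constants are therefore uniform by \eqref{eq:bounds}, and continuity follows from Lemma \ref{lem:unique}.

Let $d=\sup|h_\theta-h_{\theta'}|/\Phi>0$. The supremum is attained, and after exchanging $\theta$ and $\theta'$ we may assume that $h_{\theta'}+d\Phi$ touches $h_\theta$ from above. By Lemma \ref{lem:barrier} with $\gamma=0$, the contact point lies in $[0,Z_0]$.

Suppose $d/|\theta-\theta'|\to\infty$ along a sequence. Then $|\theta-\theta'|\to0$, and a subsequence of $(h_\theta-h_{\theta'})/d$ converges to a nonzero function $v$ with $\cJ_0v=0$, $v'(0)=0$ and $|v|\leq\Phi$. Here $\cJ_0$ belongs to the limiting angle. This is an eigenfunction with eigenvalue $0$, contradicting Lemma \ref{lem:spec}.
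\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:riem}]
All flows considered stay in a fixed compact neighbourhood of $x_0$. For $x\in\partial\cN$, use Fermi coordinates built from normal coordinates on $\partial\cN$ at $x$, and divide them by $\lambda$. Call a flow $\e$-close at $(x,t,\lambda)$ if
$$\lambda\leq\e^4,\qquad\operatorname{dist}(x,x_0)\leq\e_0,$$
and Definition \ref{def:close} holds in these coordinates with $h=h_{\vartheta(x)}$. A slab now means a whole collar of $\partial\cN$, and (c) is required at all points of $\cN$ outside the corresponding collar.

On the region $|X|\leq C\e^{-2/3}$, the rescaled metric is Euclidean and the angle is $\vartheta(x)$, up to errors $O(\e^3)$ in every $C^j$ norm. We now follow the proofs of Lemma \ref{lem:linear} and Proposition \ref{pro:improve} along a sequence with $\e_i\to0$ and centres tending to $x_0$. There are four things to check.

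\begin{enumerate}
\item The barriers have bounded slope and curvature. So their mean curvature and their contact angle change by $O(\e_i^3)$. Both inequalities in Lemma \ref{lem:barrier} hold with a margin $\beta\geq c(L)\e_i$, and therefore persist.

\item Shrinking geodesic balls and (A3) are used only at scales tending to zero, where they are valid with slightly different constants.

\item The linear problem for $v_i$ acquires inhomogeneous terms $O(\e_i^3)$. By Lemma \ref{lem:lip} its coefficients converge to those of \eqref{eq:lin} for the angle $\theta_0$. So $v_i/\e_i$ has a limit as before, and $L$ and $C$ can be taken to be those of $\theta_0$.

\item The new centre is at rescaled distance $O(\e_i)$ from the old one. With parallel transported axes, the new coordinates have the same function $z$, and they differ from a translate of the old ones by $O(\e_i^3)$ on the region above. The model angle changes by $O(\e_i^5)$. By Lemma \ref{lem:lip} the model changes by $O(\e_i^5)\Phi$. Both errors are $o(\e_i)\Phi$, and they are absorbed by doubling $C_3$.
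\end{enumerate}

Thus Proposition \ref{pro:improve} holds for small $\e_0$, as long as the new centre is within $\e_0$ of $x_0$. The condition $\lambda'\leq(\e/2)^4$ follows from $e^L\geq16$. If we start at $x_0$ with a small scale, all centres remain within this distance by \eqref{eq:centres}. The proof of Proposition \ref{pro:converge} then gives conical detachment with model $N_{\vartheta(x_*)}$.

It remains to produce initial data. Take the Euclidean flow of a strictly convex drop in $\cU_{\theta_0}$. A rescaled slice at a late time has $H>0$ and is $\e_0$-close with room to spare, as in Section 4. Place this slice in Fermi coordinates at $x_0$, at a scale $\lambda\to0$. Its contact angle differs from $\vartheta$ by $O(\lambda)$, and a smooth perturbation of relative size $O(\lambda)$ near the contact line corrects this. For small $\lambda$ we obtain an arbitrarily small drop with $H>0$ that is $\e_0$-close with room to spare. By (A1), the flow of every nearby drop is $\e_0$-close at a slightly later time, and hence detaches conically.
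\end{proof}

\appendix
\section{Some facts about parabolic equations}\label{app}
A point is \emph{regular at time $T$} if, in some neighbourhood of it, $M_t$ converges smoothly as $t\to T$ to an embedded hypersurface. The limit may be empty, and it must meet the wall only along its boundary, at the prescribed angle. Other points are \emph{singular}.

\smallskip\noindent\textbf{(A1) Well-posedness.} A $C^{2,\alpha}$ drop has a unique flow on a maximal interval $[0,T)$, which is smooth for $t>0$. For $0<t<T$, the slice $K_t$ depends continuously in $C^\infty$ on the initial drop. If $T<\infty$, some point is singular at time $T$. Writing $M_t$ as a graph over a fixed hypersurface reduces these statements to the theory of quasilinear oblique derivative problems \cite{Lie}; see also \cite{Freire,BK}.

\smallskip\noindent\textbf{(A2) Comparison.} Let $K_t$ be a flow of drops and let $K'_t$ be a smooth family of regions. Suppose the boundary of $K'_t$ has inward speed at least its mean curvature, and has contact angle at least $\theta$ wherever it meets the wall. Then the inclusion $K'_t\subset K_t$ is preserved. With both inequalities reversed, $K_t\subset K'_t$ is preserved. The same holds within a slab, provided there is no contact on those faces of the slab that are not the wall. This is the strong maximum principle together with Hopf's lemma. In particular, if a ball $B_R(Y)\subset\{z>0\}$ misses $M_{t_0}$, then the concentric ball of radius $\sqrt{R^2-2n(t-t_0)}$ misses $M_t$.

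\smallskip\noindent\textbf{(A3) Local regularity.} We call $M$ \emph{$R$-regular at $Y$} if $B_R(Y)$ does not meet the wall and $M\cap B_R(Y)$ is either empty or the part in $B_R(Y)$ of a single graph, over some hyperplane, of a function $f$ with $|Df|+R|D^2f|<1/100$. There is $\Gamma=\Gamma(n)\geq1$ with the following property. If $M_{t_0}$ is $\Gamma R$-regular at $Y$, then $M_t$ is $R$-regular at $Y$ for $t_0\leq t\leq t_0+R^2$ with $t<T$. If $T\leq t_0+R^2$, then $Y$ is regular at time $T$. This follows from the local estimates of Ecker and Huisken \cite{EH}. For small balls in a Riemannian manifold see \cite{CY}.

\smallskip\noindent\textbf{(A4) Estimates for graphs.} A bounded graph over a fixed Euclidean domain that moves by mean curvature has interior bounds on all derivatives, depending only on its oscillation and on the distance to the parabolic boundary \cite{EH}. Suppose a radial graph solves \eqref{eq:flow} with $r$, $1/r$ and the gradient bounded. Then the problem is uniformly parabolic and uniformly oblique. The H\"older gradient estimate and the Schauder estimates \cite[Chapters IV, XII and XIII]{Lie} give local bounds on all derivatives up to the wall for positive times. They give local $C^{2,\alpha}$ bounds up to the initial time if the initial graph is bounded in $C^3$.

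\smallskip\noindent\textbf{(A5) Sturm's theorem.} Consider a nontrivial solution of a linear parabolic equation in one space variable, with smooth coefficients, on a smoothly varying interval. Suppose that at each end it either does not vanish or satisfies the Neumann condition. Then its number of zeros is finite for positive times and does not increase, and the number of its sign changes does not increase \cite{Ang}.

\end{document}
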